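\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Derivation of semilinear radiative transport\\ from nonlinear waves in random media}
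\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive radiative transport with multi-photon absorption from the nonlinear Helmholtz equation in a weakly random, time-independent Gaussian medium in two and three dimensions. The strength of the sources, the degree of the nonlinearity and the optical thickness are arbitrary. For incoherent light, the limit is the semilinear transport equation used in photoacoustic imaging, but the $(k+1)$-photon coefficient is $(k+1)!$ times the one given by the formal Wigner expansion. For a laser beam, the limit is a coupled system in which the beam and the scattered light are absorbed at different rates. In both cases the energy absorbed in a single realization converges to an explicit deterministic internal datum.
\end{abstract}

{\noindent{\bf Key words.} \small semilinear radiative transport, nonlinear Helmholtz equation, random media, kinetic limit, speckle, multi-photon absorption, photoacoustic imaging}

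\section{Introduction}

This paper derives, from a nonlinear wave equation, the transport models on which quantitative imaging of multi-photon absorption is based.

Let $\Omega\subset\R^d$ be smooth, bounded and convex, and let $\Gamma_-$ be the incoming part of $\partial\Omega\times\Sp$. The usual model for the specific intensity $u(x,v)$ is
\begin{equation}\label{eq:rte}
\begin{aligned}
v\cdot\nabla u+(\Sigma_a(\aver u)+\Sigma_s)u&=\Sigma_s\cK u &&\text{in }\Omega\times\Sp,\\
u&=f_- &&\text{on }\Gamma_-,
\end{aligned}
\qquad \Sigma_a(\rho)=\sum_{k=0}^K\sigma_{a,k}(x)\rho^k .
\end{equation}
Here $\aver u=\int u\,dv$, where $dv$ is the normalized measure on the sphere, and $\cK$ is the scattering operator. Inverse problems for this model were studied for small data in~\cite{LRZ,RZ21,SZ}. Ren and Zhong~\cite{RZ25} recently proved well-posedness for data of any size, and stability for the recovery of the absorption from the absorbed energy $H=\Sigma_a(\aver u)\aver u$.

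These results presuppose that~\eqref{eq:rte} describes the light. At the level of waves, the medium is modeled by
\begin{equation}\label{eq:wave}
-\Delta\psi-\bigl(1+\sqrt\eps\,V(y)\bigr)\psi-i\eps N(\eps y,\psi)=f(y),\qquad
N(x,\psi)=\sum_{k=0}^K\alpha_k(x)|\psi|^{2k}\psi ,
\end{equation}
for $y\in\R^d$. The variable $y$ is on the scale of the wavelength, $x=\eps y$ is on the scale of the mean free path, and $V$ is a random field. The passage to a transport equation has been carried out only formally, by Kraisler, Li, Ren, Schotland and Zhong~\cite{KLRSZ}. Working in a paraxial approximation, they expand the Wigner transform and find $\sigma_{a,k}=\alpha_k$. Their expansion replaces $|\psi|^2$ in the nonlinear term by its local average. However, $|\psi|^2$ has speckle oscillations of order one. The nonlinear term therefore acts as a second random medium, which depends on the solution and is correlated with $V$.

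Our first goal is to find and prove the limit of~\eqref{eq:wave} as $\eps\to0$, with no smallness assumption. This is Theorem~\ref{thm:main}. Our second goal is to determine what photoacoustic data measure in this limit. Section~\ref{sec:inv} shows that~\eqref{eq:rte} is correct for incoherent light, with $\sigma_{a,k}=(k+1)!\Re\alpha_k$, and that it must be replaced by a coupled system for laser light.

For linear waves, the transport limit was derived formally in~\cite{RPK} and proved in various settings in~\cite{Sp,EY,LS}. Gaussian speckle statistics were proved for a linear paraxial model in~\cite{BN}. The factorial enhancement of nonlinear processes by Gaussian light is classical in optics~\cite{DB}. Wellens and Gr\'emaud~\cite{WG} obtained equations for the coherent and diffuse intensities in nonlinear random media by summing diagrams, and our limit system has the structure they predict. The rigorous theory of wave turbulence~\cite{DH} concerns a different regime, with a Hamiltonian nonlinearity and no random medium. We know of no earlier rigorous derivation of a transport equation with multi-photon absorption from a wave equation in a random medium.

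The proof never expands the nonlinearity. From a solution of the expected limit system we build a linear wave field, which is locally Gaussian, and insert it into~\eqref{eq:wave}. The residual is as large as the nonlinear term itself. We show that its spectral measure gives no mass to the unit sphere, precisely when the effective coefficients are the right ones. A corrector of size $\eps$ then removes the residual, and monotonicity of $N$ controls the true solution. This is in the spirit of the perturbed test function method~\cite{Ev}, and it occupies Section~\ref{sec:nonlin}. The auxiliary linear estimates are proved in Section~\ref{sec:lin}. There we adapt the resolvent method of Black, Drogin and Hern\'andez~\cite{BDH} for the Anderson model, which combines random matrix bounds, concentration and Gaussian integration by parts. We also use second order Poincar\'e inequalities~\cite{Ch,NPR}.

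\section{The forward problems}\label{sec:forw}

Throughout, $d\in\{2,3\}$, $\lambda=\sqrt\eps$ and $P_0=-\Delta-1$. The $L^2$ product $(\cdot,\cdot)$ is antilinear in its first argument, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. We put $\hat g(\xi)=\int e^{-i\xi\cdot y}g(y)\,dy$. Functions of two variables are transformed in the second.

Let $W$ be a real white noise on $\R^d$ and $Z$ an independent circular complex white noise. The medium and the source are
\begin{equation}\label{eq:Vf}
V(y)=\int\kappa(\eps w,y-w)\,dW(w),\qquad
f(y)=-i\eps F(\eps y)e^{iv_0\cdot y}+\lambda\int h(\eps w,y-w)\,dZ(w).
\end{equation}
The first term of $f$ emits a coherent beam in the direction $v_0\in\Sp$, and the second emits incoherent light. Either may vanish. We make the following assumptions.
\begin{enumerate}
\item[$(\cA)$.] (Absorption) The $\alpha_k$ are bounded, measurable and complex valued. For some $a_0,c_0>0$,
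\[
\Re\alpha_0\ge a_0,\qquad (k+1)\Re\alpha_k-k|\alpha_k|\ge c_0|\alpha_k|\quad(0\le k\le K).
\]
Outside a ball, $\alpha_0$ is a real constant $a_\infty$ and $\alpha_k=0$ for $k\ge1$.
\item[$(\cB)$.] (Medium) $\kappa\in C_c^\infty(\R^d\times\R^d)$ is real, and radial in its second variable.
\item[$(\cC)$.] (Sources) $F$ is bounded and measurable with compact support. The function $h$ is Schwartz, with compact support in its first variable.
\end{enumerate}
The second inequality in $(\cA)$ holds for all real $\alpha_k\ge0$. It also permits Kerr refraction. For $k=1$ it allows $|\Im\alpha_1|\le c\Re\alpha_1$ with any $c<\sqrt3$.

\subsection{The wave model}

The derivative of $\psi\mapsto\alpha|\psi|^{2k}\psi$ in the direction $e$, multiplied by $\bar e$, has real part at least $((k+1)\Re\alpha-k|\alpha|)|\psi|^{2k}|e|^2$. Integrating along a segment gives, for $\psi_1,\psi_2\in\mathbb C$,
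\begin{equation}\label{eq:mono}
\begin{aligned}
\Re\bigl[(N(x,\psi_1)-N(x,\psi_2))\overline{(\psi_1-\psi_2)}\bigr]
&\ge c\sum_k|\alpha_k|(|\psi_1|+|\psi_2|)^{2k}|\psi_1-\psi_2|^2\\
&\ge c'|N(x,\psi_1)-N(x,\psi_2)|\,|\psi_1-\psi_2| .
\end{aligned}
\end{equation}
Let $\mathcal V$ be the reflexive space of $\psi\in H^1(\R^d)$ with $\sum_k\int|\alpha_k(\eps y)||\psi|^{2k+2}dy<\infty$.

\begin{lemma}
Almost surely, \eqref{eq:wave} has a unique weak solution $\psi_\eps\in\mathcal V$.
\end{lemma}
\begin{proof}
Almost surely $V\in L^\infty$ and $f\in L^2$. Write the equation as $\mathcal M\psi=if$, where $\mathcal M\psi=i(P_0-\lambda V)\psi+\eps N(\eps y,\psi)$. Let $g=\psi_1-\psi_2$. By~\eqref{eq:mono}, if $t>0$ is small in terms of $\eps$ and $\|V\|_\infty$, then
\[
\Re\bigl[(1-it)(g,\mathcal M\psi_1-\mathcal M\psi_2)\bigr]\ge t\|\nabla g\|^2+c\eps\sum_k\int|\alpha_k||g|^{2k+2}.
\]
Thus $(1-it)\mathcal M:\mathcal V\to\mathcal V'$ is continuous, strictly monotone and coercive. It is bijective by the Browder--Minty theorem~\cite{Li}. The same inequality shows that $\psi_\eps$ depends continuously on $(V,f)$, so it is measurable.
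\end{proof}

\subsection{The transport model}

Let $R_0(z)$ be the outgoing Green's function of $P_0$, that is, $\frac i4H_0^{(1)}(|z|)$ for $d=2$ and $e^{i|z|}/(4\pi|z|)$ for $d=3$. The same symbol denotes convolution with it. With $c_2=1/4$ and $c_3=1/(4\pi)$,
\begin{equation}\label{eq:imR}
(2\pi)^{-d}\int\Im\hat R_0(\xi)\,g(\xi)\,d\xi=c_d\int_{\Sp}g\,dv .
\end{equation}
Put $\mathsf C_x(z)=\int\kappa(x,z+z')\kappa(x,z')\,dz'$, and define
\begin{gather*}
s(x,v,v')=c_d|\hat\kappa(x,v-v')|^2,\qquad \Sigma_s=\int s\,dv',\qquad \Sigma_s\cK u=\int s(x,v,v')u(x,v')\,dv',\\
q(x,v)=c_d|\hat h(x,v)|^2,\qquad \theta(x)=\int\mathsf C_x(z)R_0(z)e^{-iv\cdot z}\,dz .
\end{gather*}
By radial symmetry, $\Sigma_s$ and $\theta$ do not depend on $v\in\Sp$. By~\eqref{eq:imR}, $\Im\theta=\Sigma_s$. The effective absorption coefficients of the coherent and the diffuse light are
\begin{equation}\label{eq:eff}
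\begin{aligned}
\Sigma_c(x,I,\rho)&=\sum_{k=0}^K\alpha_k(x)\sum_{j=0}^k j!\binom{k+1}{j}\binom kj I^{k-j}\rho^j,\\
\Sigma_d(x,I,\rho)&=\sum_{k=0}^K(k+1)\alpha_k(x)\sum_{j=0}^k j!\binom kj^2 I^{k-j}\rho^j .
\end{aligned}
\end{equation}
If $\cZ$ is a centered circular Gaussian variable of variance $\rho$ and $|A|^2=I$, Wick's formula gives
\begin{equation}\label{eq:wick}
\E N(x,A+\cZ)=\Sigma_cA,\qquad \E\bigl[N(x,A+\cZ)\bar\cZ\bigr]=\Sigma_d\,\rho .
\end{equation}
The limit system, for a beam amplitude $A(x)$ and a diffuse intensity $u(x,v)$ on the whole space, is
\begin{equation}\label{eq:sys}
\begin{aligned}
2v_0\cdot\nabla A+\bigl(\Sigma_c(x,I,\rho)-i\theta\bigr)A&=F, &\quad I&=|A|^2,\\
v\cdot\nabla u+\bigl(\Re\Sigma_d(x,I,\rho)+\Sigma_s\bigr)u&=\Sigma_s\cK u+s(x,v,v_0)I+q, &\rho&=\aver u .
\end{aligned}
\end{equation}
By a solution we mean a distributional solution with $A,u\in L^2\cap L^\infty$ and $u\ge0$.

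For bounded $a(x)$ with $\Re a\ge a_0$, set
\[
\cT_a=2v_0\cdot\nabla+a-i\theta,\qquad \cL_a=v\cdot\nabla+\Re a+\Sigma_s(1-\cK).
\]
By linear transport theory~\cite{DL}, these operators and their adjoints have inverses of norm at most $1/a_0$ on $L^p$, $1\le p\le\infty$, and $\cL_a^{-1}$ preserves positivity. If $a$ has bounded derivatives of all orders, differentiating the equations, first in $x$ and then in $v$, shows that the inverses are bounded on each $W^{m,p}$.

\begin{lemma}\label{lem:exist}
The system~\eqref{eq:sys} has a solution.
\end{lemma}
\begin{proof}
We follow the fixed-point argument of~\cite{RZ25}. Let $B$ be a ball containing the supports of $F$, $\alpha_0-a_\infty$ and the $\alpha_k$, $k\ge1$. Put $C_0=a_0^{-1}(\|q\|_\infty+\|s\|_\infty\|F\|_\infty^2a_0^{-2})$, and take $m\in L^2(B)$ with $0\le m\le C_0$.

With $\rho=m$, the first equation is an ordinary differential equation on each line of direction $v_0$. We solve it with $A=0$ upstream of $B$. Since $\Re\Sigma_c\ge a_0$, we have $|A|\le\|F\|_\infty/a_0$, and $A$ decays exponentially downstream. By Gronwall's inequality, $A$ depends continuously on $m$ in $L^2$. Let $u=\cL_a^{-1}(q+s(\cdot,\cdot,v_0)|A|^2)$ with $a=\Sigma_d(x,|A|^2,m)$. Then $0\le u\le C_0$, the map $m\mapsto u$ is continuous in $L^2$, and $u$ and $v\cdot\nabla u$ are bounded in $L^2$. The averaging lemma~\cite{GLPS} bounds $\aver u$ in $H^{1/2}$. So $m\mapsto\aver u|_B$ is compact, and Schauder's theorem gives a fixed point.
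\end{proof}

\subsection{The main result}

To a pair $(A,u)$ and a point $x$ we associate the random field
\begin{equation}\label{eq:Psi}
\Psi_x(z)=A(x)e^{iv_0\cdot z}+\cZ_x(z),\qquad \varrho_x(z)=\int_{\Sp}u(x,v)e^{iv\cdot z}\,dv ,
\end{equation}
where $\cZ_x$ is the centered circular Gaussian field with $\E\,\cZ_x(z+z')\overline{\cZ_x(z')}=\varrho_x(z)$. The energy absorbed from the wave is
\[
H_\eps(x)=\sum_{k=0}^K\Re\alpha_k(x)\,|\psi_\eps(x/\eps)|^{2k+2}.
\]

\begin{theorem}\label{thm:main}
Assume $(\cA)$, $(\cB)$ and $(\cC)$. Then~\eqref{eq:sys} has exactly one solution $(A,u)$. For every bounded, compactly supported $\chi$, the following hold as $\eps\to0$.
\begin{enumerate}
\item[(i)] (Coherent field) $e^{-iv_0\cdot x/\eps}\,\E\psi_\eps(x/\eps)\to A(x)$ in $L^2(\R^d)$.
\item[(ii)] (Transport) For every $z\in\R^d$, in $L^1(\mathbb P)$,
\[
\int\chi(x)\,\psi_\eps(x/\eps+z)\overline{\psi_\eps(x/\eps)}\,dx\to\int\chi(x)\Bigl(I(x)e^{iv_0\cdot z}+\int_{\Sp}u(x,v)e^{iv\cdot z}dv\Bigr)dx .
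\]
\item[(iii)] (Internal data) $\int\chi H_\eps\,dx\to\int\chi H\,dx$ in $L^1(\mathbb P)$, where $H=I\Re\Sigma_c+\rho\Re\Sigma_d$.
\item[(iv)] (Speckle) For all $z_1,\dots,z_l\in\R^d$ and every bounded Lipschitz $\Theta:\mathbb C^l\to\R$,
\[
\E\,\Theta\bigl((e^{-iv_0\cdot x/\eps}\psi_\eps(x/\eps+z_j))_j\bigr)\to\E\,\Theta\bigl((\Psi_x(z_j))_j\bigr)\quad\text{in }L^1_{\rm loc}(dx).
\]
\end{enumerate}
\end{theorem}

Statement (ii) is the convergence of the Wigner transform of a single realization to $I\delta_{v_0}+u$, written in the variable dual to $v$.

\section{The linear wave field}\label{sec:lin}

In this section $F\in C_c^\infty$, and $a$ is a smooth complex function with $\Re a\ge a_0$ and $a=a_\infty$ outside a ball. We set
\[
U=\lambda V+i\eps a(\eps y),\qquad G_\eta=(P_0-i\eta-U)^{-1},\qquad G=G_0,\qquad \phi=Gf .
\]
Taking imaginary parts gives $\|G_\eta\|\le(\eta+a_0\eps)^{-1}$ for $\eta\ge0$. Let $A=\cT_a^{-1}F$ and $u=\cL_a^{-1}(q+s(\cdot,\cdot,v_0)|A|^2)$. These functions are smooth and integrable. Define $\Psi_x$ by~\eqref{eq:Psi}.

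Let $B$ be any ball whose interior contains the supports in $x$ of $F$, $h$, $\kappa$ and $a-a_\infty$, and let $B_\eps=\eps^{-1}B$. We write $Y\prec\gamma$ if $\|Y\|_{L^p(\mathbb P)}\le C_{p,\delta}\,\eps^{-\delta}\gamma$ for all $p<\infty$ and $\delta>0$. This relation is preserved by products, and by maxima over $O(\eps^{-C})$ variables that satisfy it uniformly.

\begin{proposition}\label{prop:lin}
We have $\eps^{d/2}\|\E\phi-A(\eps y)e^{iv_0\cdot y}\|\to0$ and $\|\phi\|_{L^\infty(B_\eps)}\prec1$. For fixed $z_1,\dots,z_l$, every joint moment of the variables $e^{-iv_0\cdot x/\eps}\phi(x/\eps+z_j)$ and their conjugates converges, uniformly for $x\in B$, to the corresponding moment of the $\Psi_x(z_j)$.
\end{proposition}

\subsection{Preliminaries}

Write $k_w(y)=\kappa(\eps w,y-w)$ and $h_w(y)=h(\eps w,y-w)$, regard $k_w$ as a multiplication operator, and put $\cS[E]=\int k_wEk_w\,dw$. If operators $E_w$ have kernels supported within a fixed distance of $(w,w)$, the Cauchy--Schwarz inequality gives
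\begin{equation}\label{eq:loc}
\Bigl\|\int E_w\,dw\Bigr\|\le C\sup_w\|E_w\| .
\end{equation}

Let $D$ be the Malliavin derivative with respect to $(W,Z)$, and $D_w$ its component along $W$ at $w$. Then $D_wG_\eta=\lambda G_\eta k_wG_\eta$. All functionals below are smooth functions of $(V,f)\in L^\infty\times L^2$ whose derivatives grow polynomially. We use four standard facts.
\begin{enumerate}
\item[(G1)] $\E[Y\int g\,dW]=\E\int g(w)D_wY\,dw$.
\item[(G2)] $\|Y-\E Y\|_{L^p(\mathbb P)}\le C_p\|DY\|_{L^p(\mathbb P)}$ for $p\ge2$.
\item[(G3)] For real centered $Y=(Y_1,\dots,Y_n)$ there are random variables $T_{jl}$ such that $\E[Y_j\mathsf p(Y)]=\sum_l\E[T_{jl}\partial_l\mathsf p(Y)]$ for all polynomials $\mathsf p$. They satisfy $\E T_{jl}=\E Y_jY_l$ and
\[
\|T_{jl}-\E T_{jl}\|_{L^p(\mathbb P)}\le C_p\max_i\|DY_i\|_{L^{2p}(\mathbb P)}\max_i\bigl\|\|D^2Y_i\|_{\rm op}\bigr\|_{L^{2p}(\mathbb P)} .
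\]
\item[(G4)] If the $E_w$ are self-adjoint and $\int\|E_w\|_{\rm HS}^2dw<\infty$, then for integers $m\ge1$ we have $\E\Tr(\int E_w\,dW(w))^{2m}\le C_m\Tr(\int E_w^2\,dw)^m$.
\end{enumerate}
For (G1)--(G3) see~\cite{NPR}. In (G3) one takes $T_{jl}=\langle DY_l,-DL^{-1}Y_j\rangle$, with $L$ the Ornstein--Uhlenbeck generator, and applies (G2) and Mehler's formula. Fact (G4) is the noncommutative Khintchine inequality~\cite{Bu}.

Put $\Lambda_t=(|P_0|+t)^{1/2}$ and $\|g\|_\pm=\|\Lambda_\eps^{\pm1}g\|$. Then
\begin{equation}\label{eq:emb}
\|g\|\le\eps^{-1/2}\|g\|_+,\qquad \|g\|_6+\eps^{1/8}\|g\|_4+\eps^{1/4}\|g\|_3\le C|\log\eps|^{1/2}\|g\|_+ .
\end{equation}
For the $L^6$ bound, use the Stein--Tomas estimate $\|\widehat{g\,dv}\|_{L^6(\R^d)}\le C\|g\|_{L^2(\Sp)}$~\cite{St} on each sphere of radius $r\in[\frac12,2]$, and then Cauchy--Schwarz in $r$. For the remaining frequencies use $H^1\subset L^6$. The other bounds follow by interpolation. By duality, $\|g\|_-\le\eps^{-1/2}\|g\|$ and $\|g\|_-\le C|\log\eps|^{1/2}\|g\|_{6/5}$.

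Gaussian moment bounds, the embedding $W^{1,p}\subset L^\infty$ for large $p$, and the last two inequalities give
\begin{equation}\label{eq:data}
\|V\|_\infty\prec1,\qquad \|f\|_\infty\prec\lambda,\qquad \|f\|+\|f\|_-\prec\lambda\eps^{-d/2}.
\end{equation}

\begin{lemma}\label{lem:res}
Uniformly for $t\in[\eps,1]$ and $\eta\in[0,\lambda]$,
\[
\|\Lambda_t^{-1}U\Lambda_t^{-1}\|\prec(\eps/t)^{1/2},\qquad \|\Lambda_{\eps+\eta}G_\eta\Lambda_{\eps+\eta}\|\prec1 .
\]
\end{lemma}
\begin{proof}
The term $i\eps a$ contributes $O(\eps/t)$ to the first norm. For $V$, apply (G4) with $E_w=\Lambda_t^{-1}k_w\Lambda_t^{-1}$. By~\eqref{eq:loc} and~\eqref{eq:emb},
\[
\Bigl\|\int E_w^2\,dw\Bigr\|=\|\Lambda_t^{-1}\cS[\Lambda_t^{-2}]\Lambda_t^{-1}\|\le C|\log\eps|/t .
\]
Since $d\le3$, the symbol of $\Lambda_t^{-2}$ has $L^2$ norm $O(\eps^{-1})$. Young's inequality in Fourier space then gives $\|E_w\|_{\rm HS}^2\le C\eps^{-2}$, so $\Tr\int E_w^2\,dw\le C\eps^{-d-2}$. Hence $\E\|\Lambda_t^{-1}V\Lambda_t^{-1}\|^{2m}\le C_m(|\log\eps|/t)^{m-1}\eps^{-d-2}$. Taking $m$ large proves the first bound.

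Suppose that $t\ge\eps+\eta$ and $\|\Lambda_t^{-1}U\Lambda_t^{-1}\|\le\frac14$. Since $\|\Lambda_t(P_0-it)^{-1}\Lambda_t\|\le\sqrt2$, a Neumann series gives $\|\Lambda_tG_t\Lambda_t\|\le3$. The identity
\[
G_\eta=G_t-i(t-\eta)G_t^2-(t-\eta)^2G_tG_\eta G_t
\]
then yields $\|\Lambda_{\eps+\eta}G_\eta\Lambda_{\eps+\eta}\|\le12+9t\|G_\eta\|$. For small $\delta>0$, the first bound allows $t=\eps^{-\delta}(\eps+\eta)$ outside an event whose probability is smaller than any power of $\eps$. On that event take $t=C(1+\|V\|_\infty)$. This proves the second bound.
\end{proof}

In particular $\|G_\eta\|_{L^{6/5}\to L^6}\prec1$. From~\eqref{eq:data} and the equation for $\phi$ we also obtain
\begin{equation}\label{eq:apriori}
\|\phi\|\prec\eps^{-d/2},\qquad \|P_0\phi\|\prec\lambda\eps^{-d/2}.
\end{equation}

\subsection{The Green's function near the diagonal}

Let $\omega_w(y)=(1+|y-w|^2)^{-2}$.

\begin{lemma}\label{lem:local}
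The quantity $\mathfrak e=\sup_{w\in B_\eps}\|\omega_w(G-R_0)\omega_w\|$ satisfies $\mathfrak e\prec\eps^{1/40}$.
\end{lemma}
\begin{proof}
The weights at nearby points are comparable, so it suffices to give a uniform bound for a single $w_0\in B_\eps$. Write $\omega=\omega_{w_0}$, and let $g_1,g_2$ be Schwartz functions with $\|\omega^{-1}g_j\|+\|\omega^{-1}\nabla g_j\|\le1$. We first prove
\begin{equation}\label{eq:scalar}
(g_1,(G-R_0)g_2)\prec\eps^{1/4}.
\end{equation}
By Schur's test and~\eqref{eq:emb}, $\|D(g_1,Gg_2)\|\le C\lambda\|G^*g_1\|_4\|Gg_2\|_4\prec\eps^{1/4}$. By (G2), it remains to treat the expectation.

Let $m(\eta)=\E(g_1,G_\eta g_2)$ and $R_\lambda=(P_0-i\lambda)^{-1}$. From $G_\lambda-R_\lambda=R_\lambda UG_\lambda$ and Lemma~\ref{lem:res} we get $m(\lambda)-(g_1,R_\lambda g_2)\prec\eps^{1/4}$. The explicit kernels satisfy $|R_\lambda(z)-R_0(z)|\le C\lambda(1+|z|)^{1/2}$. So~\eqref{eq:scalar} follows if
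\[
m'(\eta)=i\,\E(g_1,G_\eta^2g_2)\prec1\qquad\text{uniformly for }0\le\eta\le\lambda .
\]

We use the dilation commutator of Mourre theory~\cite{Mo}. Let $\mathsf X=(y-w_0)\cdot\nabla$. Since $[-\Delta,\mathsf X]=-2\Delta$ and $G_\eta$ preserves the Schwartz space,
\[
2(1+i\eta)G_\eta^2=\mathsf XG_\eta-G_\eta\mathsf X-2G_\eta-G_\eta\bigl(2U+(\mathsf XU)\bigr)G_\eta .
\]
The functions $g_j$ and $\mathsf Xg_j$ are bounded in $L^{6/5}$, and $\mathsf X(a(\eps y))=O(1)$. By Lemma~\ref{lem:res}, each term on the right contributes $\prec1$, except possibly the one containing $\lambda\mathsf XV$. For this term, (G1) gives
\[
\E\,G_\eta(\lambda\mathsf XV)G_\eta=\eps\,\E\,G_\eta\mathsf JG_\eta,\qquad
\mathsf J=\int\bigl[k_wG_\eta(\mathsf Xk_w)+(\mathsf Xk_w)G_\eta k_w\bigr]dw .
\]
Now $\mathsf Xk_w=-(w-w_0)\cdot\nabla_wk_w+\tilde k_w$, where
\[
\tilde k_w(y)=(y-w)\cdot(\nabla_2\kappa)(\eps w,y-w)+\eps(w-w_0)\cdot(\nabla_1\kappa)(\eps w,y-w)
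\]
is uniformly bounded and supported near $w$. Integrating by parts in $w$,
\[
\mathsf J=d\,\cS[G_\eta]+\int[k_wG_\eta\tilde k_w+\tilde k_wG_\eta k_w]\,dw .
\]
By~\eqref{eq:loc}, $\|\mathsf J\|\le C\|G_\eta\|_{L^{6/5}\to L^6}\prec1$. Also $\eps\|G_\eta^*g_1\|\|G_\eta g_2\|\prec1$. This proves~\eqref{eq:scalar}.

Let $E=\omega(G-R_0)\omega$, and let $\Pi$ project onto the Hermite functions centered at $w_0$ of degree at most $n$. There are $O(n^d)$ of them, and their gradients have norm $O(n^{1/2})$. Thus~\eqref{eq:scalar} gives $\|\Pi E\Pi\|\prec n^{d+1}\eps^{1/4}$. For the remaining modes we use
\[
\|(1-\Pi)g\|\le Cn^{-1/2}\bigl(\|\nabla g\|+\||y-w_0|g\|\bigr).
\]
Let $g'$ be $G\omega j$ or $R_0\omega j$, with $\|j\|=1$. Then $\|(1+|y-w_0|)\omega g'\|\prec1$, by the $L^6$ bound in the first case and by the explicit kernel in the second. The equation for $g'$ gives $\|\omega\nabla g'\|\le C(\|\omega g'\|+\|\omega\Delta g'\|)\prec1$. Hence $\|(1-\Pi)E\|\prec n^{-1/2}$. The same holds for $E(1-\Pi)$, since $E$ equals its transpose. Take $n\approx\eps^{-1/20}$.
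\end{proof}

\subsection{First and second moments}

For $b\in C_b^\infty(\R^{2d})$, let $\Op(b)$ be the Weyl quantization of $b(\eps y,\xi)$. It is bounded on $L^2$, its adjoint is $\Op(\bar b)$, and $\Op(b)\Op(b')=\Op(bb')+O(\eps)$. The constants depend on finitely many derivatives of the symbols~\cite[Chapter 4]{Zw}. Put
\[
\cW[b]=\eps^d\,\E(\phi,\Op(b)\phi),\qquad \mu[b]=\int b(x,v_0)|A|^2dx+\iint b(x,v)u(x,v)\,dv\,dx .
\]

\begin{lemma}\label{lem:weak}
With $c=1/50$ and some integer $m$,
\[
\eps^{d/2}\|\E\phi-A(\eps y)e^{iv_0\cdot y}\|\le C\eps^c,\qquad |\cW[b]-\mu[b]|\le C\eps^c\|b\|_{C^m}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the collision operators.} Let $\varphi\in C_b^\infty$ be real and supported in $|\xi|\le2$, and let $Q=\Op(\varphi)$. Errors involving $\varphi$ are bounded by a fixed $C^m$ norm of $\varphi$. The kernel of $Q$ decays rapidly off the diagonal, so Schur's test gives
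\begin{equation}\label{eq:freeze}
\|\omega_w^{-1}Q\omega_w\|\le C,\qquad \|\omega_w^{-1}(Q-\varphi(\eps w,-i\nabla))\omega_w^2\|\le C\eps .
\end{equation}
By~\eqref{eq:loc}, up to errors of norm $O(\mathfrak e+\eps)$, we may replace $\cS[G]$ by $\cS[R_0]$ and $\cS[G^*Q]$ by $\int k_wR_0^*\varphi(\eps w,-i\nabla)k_w\,dw$.

Both of these operators have kernels of the form
\[
\int\kappa(\eps w,y-w)\,n_{\eps w}(y-y')\,\kappa(\eps w,y'-w)\,dw .
\]
In the first case $n_x=R_0$. In the second $\hat n_x=\overline{\hat R_0}\,\varphi(x,\cdot)$, so $n_x$ is bounded and smooth in $x$. By Schur's test, replacing $\eps w$ by $\eps(y+y')/2$ costs $O(\eps)$. The resulting Weyl symbol is
\[
\int\mathsf C_x(z)n_x(z)e^{-i\xi\cdot z}dz=(2\pi)^{-d}\int|\hat\kappa(x,\xi-\xi')|^2\hat n_x(\xi')\,d\xi' ,
\]
which lies in $C_b^\infty$. Call the two symbols $\vartheta_0$ and $\vartheta_\varphi$. We have shown that
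\begin{equation}\label{eq:coll}
\cS[G]=\Op(\vartheta_0)+O(\mathfrak e+\eps),\qquad \cS[G^*Q]=\Op(\vartheta_\varphi)+O(\mathfrak e+\eps).
\end{equation}
On $|\xi|=1$ we have $\vartheta_0=\theta$ and, by~\eqref{eq:imR}, $\Im\vartheta_\varphi=-\Sigma_s\cK\varphi$.

\emph{Step 2: the mean.} By (G1), $\E[\lambda V\phi]=\eps\,\E[\cS[G]\phi]$. Let $\tilde P=P_0-i\eps a-\eps\cS[R_0]$. Lemma~\ref{lem:local} and~\eqref{eq:apriori} give $\|\tilde P\E\phi-\E f\|\le C\eps^{1+c-d/2}$. Since $\cT_aA=F$ and $\vartheta_0(x,v_0)=\theta(x)$, we also have $\|\tilde P(A(\eps y)e^{iv_0\cdot y})-\E f\|\le C\eps^{2-d/2}$. Finally $\Im\cS[R_0]\ge0$, so $\|g\|\le(a_0\eps)^{-1}\|\tilde Pg\|$ for $g\in H^2$. The first assertion follows.

\emph{Step 3: the transport identity.} Pair $(P_0-U)\phi=f$ with $Q\phi$ and take imaginary parts and expectations. We have $[Q,P_0]=2i\eps\Op(\xi\cdot\nabla_x\varphi)$, and (G1) gives the exact formula
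\[
\E(\phi,Q\lambda V\phi)=\eps\,\E\bigl(\phi,(Q\cS[G]+\cS[G^*Q])\phi\bigr).
\]
Using~\eqref{eq:coll} and~\eqref{eq:apriori}, we obtain
\begin{equation}\label{eq:wig}
\cW[\ell]=-\eps^{d-1}\Im\E(Q\phi,f)+O(\eps^c),\qquad
\ell=-\xi\cdot\nabla_x\varphi+\varphi\Re a+\Im(\varphi\vartheta_0+\vartheta_\varphi).
\end{equation}
On $|\xi|=1$, the symbol $\ell$ equals $\cL_a^*\varphi$.

By Step 2, the coherent part of $f$ contributes $\int\varphi(x,v_0)\Re(\bar AF)\,dx+O(\eps^c)$ to the right side of~\eqref{eq:wig}. Since $Z$ is independent of $G$, the incoherent part contributes $-\eps^d\Im\int\E(Gh_w,Qh_w)\,dw$. By Lemma~\ref{lem:local}, \eqref{eq:freeze} and~\eqref{eq:imR}, this is $\iint q\varphi\,dv\,dx+O(\eps^c)$. On the other hand,
\[
v_0\cdot\nabla|A|^2+(\Re a+\Sigma_s)|A|^2=\Re(\bar AF).
\]
Together with the equation for $u$, this shows that the two main terms add up to $\mu[\cL_a^*\varphi]$. Hence $\cW[\ell]=\mu[\cL_a^*\varphi]+O(\eps^c)$.

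\emph{Step 4: duality.} We may assume that $b$ is real. Solve $\cL_a^*\varphi=b$ on $\R^d\times\Sp$, and extend $\varphi$ smoothly to a symbol supported in $\frac12\le|\xi|\le2$. Its $C^m$ norms are bounded by those of $b$. The symbol $b-\ell$ vanishes on $|\xi|=1$, so $\Op(b-\ell)=\Op(b_1)P_0+O(\eps)$ with $b_1=(b-\ell)/(|\xi|^2-1)$. By~\eqref{eq:apriori}, $\cW[b-\ell]\prec\lambda$. The second assertion follows.
\end{proof}

For a Schwartz function $\zeta$, put $Y_\zeta(x)=e^{-iv_0\cdot x/\eps}(\zeta*\phi)(x/\eps)$ and $Y^\circ_\zeta=Y_\zeta-\E Y_\zeta$.

\begin{lemma}\label{lem:point}
Uniformly for $x\in B$,
\[
\E Y_\zeta\to\hat\zeta(v_0)A(x),\qquad
\E\,Y^\circ_\zeta\overline{Y^\circ_{\zeta'}}\to\int\hat\zeta(v)\overline{\hat\zeta'(v)}\,u(x,v)\,dv,\qquad
\E\,Y^\circ_\zeta Y^\circ_{\zeta'}\to0 .
\]
\end{lemma}
\begin{proof}
Let $\phi^\tau$ be the solution obtained when $a,F,\kappa,h$ are translated by $\tau$ in the slow variable, so that $a$ becomes $a(\tau+\cdot)$, while the noises are kept fixed. The noises are invariant in law under translations, and $Z$ is also invariant under phase changes. Hence
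\begin{equation}\label{eq:shift}
\bigl(e^{-iv_0\cdot x/\eps}\phi^\tau(x/\eps+y)\bigr)_{\tau,y}\quad\text{has the same law as}\quad\bigl(\phi^{x+\tau}(y)\bigr)_{\tau,y}.
\end{equation}
The $\tau$-derivatives of $U$ and $f$ have the same form as $U$ and $f$. They therefore obey the first bound of Lemma~\ref{lem:res} and~\eqref{eq:data}. Differentiating $\phi^\tau=G^\tau f^\tau$ gives $\|\partial_\tau^\beta\phi^\tau|_{\tau=0}\|_+\prec\lambda\eps^{-d/2}$ for every $\beta$. By~\eqref{eq:shift},
\[
\int\E\bigl|\partial_x^\beta(\zeta*\phi^x)(0)\bigr|^2dx=\eps^d\,\E\|\zeta*\partial_\tau^\beta\phi^\tau|_{\tau=0}\|^2\prec1 .
\]
Apply the Sobolev embedding to the $L^2(\mathbb P)$-valued function $x\mapsto(\zeta*\phi^x)(0)$, and use~\eqref{eq:shift} again. It follows that $\E Y_\zeta$, $\E Y_\zeta\overline{Y_{\zeta'}}$ and $\E Y_\zeta Y_{\zeta'}$ are Lipschitz in $x$, with constants $O(\eps^{-\delta})$ for every $\delta>0$.

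Let $\chi$ be smooth and supported in a fixed compact set. Lemma~\ref{lem:weak}, with $b=\chi\hat\zeta\overline{\hat\zeta'}$, evaluates the integrals of the first two of these functions against $\chi$, with error $O(\eps^c\|\chi\|_{C^m})$. Take for $\chi$ an approximate identity of width $\eps^{c/(2m+2d)}$. The Lipschitz bounds then give the first two limits.

For the third limit, fix $\sigma>0$ and suppose first that $\hat\zeta$ and $\hat\zeta'$ are supported in $\{\xi\cdot v_0\le1-\sigma\}$. Then the means tend to zero. The function $e^{-2iv_0\cdot y}(\zeta*\phi)(\zeta'*\phi)$ has $L^1$ norm $\prec\eps^{-d}$ and has no frequencies in $|\xi|<2\sigma$. Therefore $\int\chi\,\E Y_\zeta Y_{\zeta'}\,dx\prec\eps\|\chi\|_{C^{d+2}}$, and as before $\E Y_\zeta Y_{\zeta'}\to0$.

In general, split each filter into such a piece and a piece whose transform is supported in $\{\xi\cdot v_0\ge1-2\sigma\}$. By the second limit, the limiting variance of the latter piece is at most a constant times the measure of the cap $\{v\cdot v_0\ge1-2\sigma\}$. Apply Cauchy--Schwarz and let $\sigma\to0$.
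\end{proof}

\subsection{Higher moments}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
The first assertion is part of Lemma~\ref{lem:weak}. Let $M=\|\phi\|_{L^\infty(B_\eps)}$. Since $H^2\subset L^\infty$, \eqref{eq:apriori} gives $M\prec\eps^{-d/2}$. Suppose that $M\prec\eps^{-\gamma}$ for some $\gamma\ge0$. We will improve this bound.

Let $\mathsf n=(n,n')$ be a unit direction for the noises, and put $V_n=\int k_wn(w)\,dw$. This function is supported in $B_\eps$, and $\|V_n\|\le C$. We have
\[
D_{\mathsf n}\phi=\lambda G\Bigl(V_n\phi+\int h_wn'(w)\,dw\Bigr),\qquad
D^2_{\mathsf n_1\mathsf n_2}\phi=\lambda G\bigl(V_{n_1}D_{\mathsf n_2}\phi+V_{n_2}D_{\mathsf n_1}\phi\bigr).
\]
The first bracket has $L^2$ norm at most $C(1+M)$. Lemma~\ref{lem:res} and~\eqref{eq:emb} thus give $\sup_{\mathsf n}\|D_{\mathsf n}\phi\|_6\prec\eps^{-\gamma}$. Write $Y_\zeta(x)=(g,\phi)$, where $g$ is bounded in $L^{6/5}$. Then $\|G^*g\|_3\prec\eps^{-1/4}$. H\"older's inequality with exponents $3,2,6$ gives
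\begin{equation}\label{eq:DD}
\|DY_\zeta\|\prec\eps^{-\gamma},\qquad \|D^2Y_\zeta\|_{\rm op}\prec\eps^{1/4-\gamma}.
\end{equation}

Let $Y$ be the real or imaginary part of $Y_\zeta^\circ(x)$, with $x\in B$. Its variance is bounded, by Lemma~\ref{lem:point}. So the variable $T$ in (G3) satisfies $T\prec1+\eps^{1/4-2\gamma}$. Taking $\mathsf p(Y)=Y^{2m-1}$ in (G3) gives $\|Y\|_{L^{2m}(\mathbb P)}^2\le(2m-1)\|T\|_{L^m(\mathbb P)}$. Thus $Y_\zeta(x)\prec1+\eps^{1/8-\gamma}$, uniformly on $B$.

Fix a Schwartz function $\zeta_0$ with $\hat\zeta_0=1$ on $|\xi|\le2$. Apply the last bound to $\zeta_0$ and its first derivatives. The embedding $W^{1,p}(B_\eps)\subset L^\infty(B_\eps)$, with $p$ large, gives $\|\zeta_0*\phi\|_{L^\infty(B_\eps)}\prec1+\eps^{1/8-\gamma}$. Moreover,
\[
\phi-\zeta_0*\phi=J*\bigl((U-i\eps a_\infty)\phi+f\bigr),\qquad \hat J=\frac{1-\hat\zeta_0}{|\xi|^2-1-i\eps a_\infty}.
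\]
The kernel $J$ is bounded in $L^1$, and $U-i\eps a_\infty$ is supported in $B_\eps$. Hence
\begin{equation}\label{eq:high}
\|\phi-\zeta_0*\phi\|_\infty\prec\lambda\eps^{-\gamma}.
\end{equation}
We conclude that $M\prec1+\eps^{1/8-\gamma}$. After finitely many repetitions, $M\prec1$.

We may now take $\gamma=0$ in~\eqref{eq:DD}. Apply (G3) to the real and imaginary parts of finitely many $Y_\zeta^\circ(x)$. Then $T_{jl}-\E T_{jl}\prec\eps^{1/4}$, so
\[
\E[Y_j\mathsf p(Y)]=\sum_l\E[Y_jY_l]\,\E[\partial_l\mathsf p(Y)]+o(1).
\]
This is the recursion for Gaussian moments. By induction on the degree, all moments converge to those of the Gaussian vector with the mean and covariance found in Lemma~\ref{lem:point}. Choose the filters $\zeta_0(\cdot+z_j)$, whose transforms equal $e^{iv\cdot z_j}$ on the sphere, and remove $\zeta_0$ by~\eqref{eq:high}.
\end{proof}

\section{Transition from waves to transport}\label{sec:nonlin}

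We return to the assumptions of Theorem~\ref{thm:main}, and fix any solution $(A,u)$ of~\eqref{eq:sys}.

\subsection{The reference field and its residual}

Evaluate $\Sigma_c$ and $\Sigma_d$ on this solution, and put
\[
a=\Sigma_d,\qquad \tilde F=F+(\Sigma_d-\Sigma_c)A .
\]
Then $\cT_aA=\tilde F$ and $\cL_au=q+s(\cdot,\cdot,v_0)|A|^2$. A linear medium absorbs the beam and the diffuse light at the same rate, and the change of source compensates for this.

Let $a_n$ and $F_n$ be mollifications of $a$ and $\tilde F$. They are uniformly bounded, $\Re a_n\ge a_0$, and $a_n-a$ and $F_n-\tilde F$ tend to zero in $L^2$. Fix a ball $B$ containing the supports of all $a_n-a_\infty$ and $F_n$, and of $F$, $\alpha_0-a_\infty$ and the $\alpha_k$, $k\ge1$.

Let $\phi_n,A_n,u_n,\Psi^n_x$ be the objects of Section~\ref{sec:lin} for the pair $(a_n,F_n)$, with the same noises $W$ and $Z$. Put $\rho_n=\aver{u_n}$. The bounds on $\cT_{a_n}^{-1}$ and $\cL_{a_n}^{-1}$ show that $(A_n,u_n)$ is uniformly bounded and tends to $(A,u)$ in $L^2$. Consequently
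\begin{equation}\label{eq:en}
e_n^2:=\int_B\Bigl(|(\Sigma_c^n-a_n)A_n+F_n-F|^2+|\Sigma_d^n-a_n|^2\rho_n\Bigr)dx\to0 ,
\end{equation}
where $\Sigma_c^n$ and $\Sigma_d^n$ are evaluated at $(x,|A_n|^2,\rho_n)$.

The field $\phi_n$ satisfies
\begin{equation}\label{eq:resid}
\begin{gathered}
(P_0-\lambda V)\phi_n-i\eps N(\eps y,\phi_n)=f-i\eps r,\\
r=N(\eps y,\phi_n)-a_n(\eps y)\phi_n+(F_n-F)(\eps y)e^{iv_0\cdot y}.
\end{gathered}
\end{equation}
The residual $r$ is supported in $B_\eps$. By Proposition~\ref{prop:lin}, for fixed $n$,
\begin{equation}\label{eq:rbound}
\|r\|_\infty\prec1,\qquad \eps^d\,\E\|r\|^2\le C .
\end{equation}
In general $r$ is not small. The next lemma shows that its resonant part is. For $0<\sigma<\frac12$, choose a smooth $\hat\zeta_\sigma$ with values in $[0,1]$, equal to $1$ near $\Sp$ and supported in $\{||\xi|-1|\le\sigma\}$.

\begin{lemma}\label{lem:nonres}
$\displaystyle\lim_{\sigma\to0}\lim_{\eps\to0}\eps^d\,\E\|\zeta_\sigma*r\|^2=e_n^2$.
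\end{lemma}
\begin{proof}
Define the limiting residual
\[
r_x(z)=N(x,\Psi^n_x(z))-a_n(x)\Psi^n_x(z)+(F_n-F)(x)e^{iv_0\cdot z}.
\]
The function $N$ commutes with multiplication by phases. So Proposition~\ref{prop:lin} gives, for each $z$,
\begin{equation}\label{eq:twopt}
\eps^d\int\E\,r(y+z)\overline{r(y)}\,dy\to\int_B\E\,r_x(z)\overline{r_x(0)}\,dx .
\end{equation}
Here the coefficients at $x+\eps z$ have been replaced by their values at $x$, which is allowed because translations are continuous in $L^2$. The left side is bounded uniformly in $z$, by~\eqref{eq:rbound}.

Fix $x$, and write $\cZ$ and $\varrho$ for the Gaussian field and the covariance belonging to $\Psi_x^n$. Expand the polynomial $r_x(z)$ in Wick products. Using again that $N$ commutes with phases, we get a finite sum
\[
r_x(z)=\sum_{j,l}c_{jl}\,e^{i(1-j+l)v_0\cdot z}:\!\cZ(z)^j\overline{\cZ(z)}^{\,l}\!:
\]
with $c_{jl}$ independent of $z$. By~\eqref{eq:wick},
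\[
c_{00}=(\Sigma_c^n-a_n)A_n+F_n-F,\qquad c_{10}\rho_n=(\Sigma_d^n-a_n)\rho_n .
\]
Orthogonality of Wick products yields
\[
\E\,r_x(z)\overline{r_x(0)}=\sum_{j,l}j!\,l!\,|c_{jl}|^2e^{i(1-j+l)v_0\cdot z}\varrho(z)^j\overline{\varrho(z)}^{\,l}=\int e^{i\xi\cdot z}\,\nu_x(d\xi).
\]
In the last expression $\nu_x=\sum j!\,l!\,|c_{jl}|^2\nu_{jl}$, and $\nu_{jl}$ is the image of the measure $(u_n(x,v)\,dv)^{\otimes(j+l)}$ under the map
\[
\xi(v_1,\dots,v_j,v_1',\dots,v_l')=v_0+\sum_{i=1}^j(v_i-v_0)-\sum_{i=1}^l(v_i'-v_0).
\]

We claim that $\nu_{jl}(\Sp)=0$ unless $(j,l)$ is $(0,0)$ or $(1,0)$. The function $|\xi|^2-1$ is real analytic on the connected manifold $(\Sp)^{j+l}$. If $l\ge1$, take $v_1'=-v_0$ and all other variables equal to $v_0$, which gives $\xi=3v_0$. If $j\ge2$, take $v_1=v_2=-v_0$ and all others equal to $v_0$, which gives $\xi=-3v_0$. In both cases the function is not identically zero, so its zero set has measure zero. This proves the claim. The two remaining measures are carried by the sphere, and therefore
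\[
\nu_x(\Sp)=|c_{00}|^2+|c_{10}|^2\rho_n(x).
\]

Integrate~\eqref{eq:twopt} against the Schwartz function whose transform is $\hat\zeta_\sigma(-\xi)^2$. This gives $\eps^d\,\E\|\zeta_\sigma*r\|^2\to\int_B\int\hat\zeta_\sigma^2\,d\nu_x\,dx$. The measures $\nu_x$ have bounded mass. By dominated convergence, the limit as $\sigma\to0$ is $\int_B\nu_x(\Sp)\,dx=e_n^2$.
\end{proof}

\subsection{Main estimate}

\begin{theorem}\label{thm:strong}
There is a constant $C$, independent of $n$, such that
\[
\limsup_{\eps\to0}\ \eps^d\,\E\sum_{k=0}^K\int|\alpha_k(\eps y)|\,|\psi_\eps-\phi_n|^{2k+2}dy\le Ce_n^2 .
\]
\end{theorem}
\begin{proof}
Fix $n$ and $\sigma$. The symbol $\hat J_\sigma=(1-\hat\zeta_\sigma)/(|\xi|^2-1)$ is smooth and of order $-2$, so $J_\sigma\in L^1$. Define the corrector $g=i\eps J_\sigma*r$. It lies in $H^2$, and by~\eqref{eq:rbound},
\begin{equation}\label{eq:corr}
P_0g=i\eps(r-\zeta_\sigma*r),\qquad \|g\|_\infty\prec\eps,\qquad \|g\|\prec\eps^{1-d/2}.
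\end{equation}
Let $\Phi=\phi_n+g\in H^2\subset\mathcal V$. By~\eqref{eq:resid},
\begin{gather*}
(P_0-\lambda V)\Phi-i\eps N(\eps y,\Phi)=f-i\eps\mathcal E,\\
\mathcal E=\zeta_\sigma*r-i\lambda^{-1}Vg+N(\eps y,\Phi)-N(\eps y,\phi_n).
\end{gather*}
We have $\|\lambda^{-1}Vg\|\prec\lambda\eps^{-d/2}$. Also $\|N(\eps y,\Phi)-N(\eps y,\phi_n)\|\prec\eps^{1-d/2}$, because $N$ is linear outside $B_\eps$ and $\|\phi_n\|_{L^\infty(B_\eps)}\prec1$. Thus
\begin{equation}\label{eq:defect}
\eps^d\,\E\|\mathcal E-\zeta_\sigma*r\|^2\to0 .
\end{equation}

Subtract the equation for $\Phi$ from~\eqref{eq:wave}, pair with $\psi_\eps-\Phi$, and take imaginary parts. The operator $P_0-\lambda V$ is symmetric and drops out, leaving
\[
\Re\bigl(\psi_\eps-\Phi,\,N(\eps y,\psi_\eps)-N(\eps y,\Phi)\bigr)=-\Re(\psi_\eps-\Phi,\mathcal E).
\]
By~\eqref{eq:mono}, $|\alpha_0|\ge a_0$ and Young's inequality,
\[
\sum_k\int|\alpha_k(\eps y)|\,|\psi_\eps-\Phi|^{2k+2}dy\le C\|\mathcal E\|^2,
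\]
where $C$ depends only on $a_0$, $c_0$ and $K$. By~\eqref{eq:corr}, $\eps^d\,\E\int|g|^{2k+2}dy\to0$. The upper limit in the theorem is therefore at most $C\lim_\eps\eps^d\,\E\|\zeta_\sigma*r\|^2$, by~\eqref{eq:defect}. Let $\sigma\to0$ and apply Lemma~\ref{lem:nonres}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove (i)--(iv) with $(\phi_n,A_n,u_n)$ in place of $(\psi_\eps,A,u)$. Statements (i) and (iv) follow from Proposition~\ref{prop:lin}, since a Gaussian law is determined by its moments.

For (ii) and (iii), let $\mathsf p(y)$ be either $\phi_n(y+z)\overline{\phi_n(y)}$ or $|\phi_n(y)|^{2k+2}$. Let $\mathsf m(x)$ be the expectation of the same expression in $\Psi_x^n$, which does not depend on $y$. Let $\mathsf p_L(y)$ be the average of $\mathsf p$ over $y+[0,L]^d$. The moments of $\mathsf p(x/\eps)$ are locally bounded in $x$, uniformly in $\eps$. Since translations are continuous in $L^1$,
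\[
\E\Bigl|\int\chi(x)(\mathsf p-\mathsf p_L)(x/\eps)\,dx\Bigr|\to0\qquad(\eps\to0).
\]
By Proposition~\ref{prop:lin} and dominated convergence, $\E|\mathsf p_L(x/\eps)-\mathsf m(x)|^2$ converges boundedly to the variance of the corresponding average for $\Psi_x^n$. The function $\int u_n(x,v)e^{iv\cdot z'}dv$ tends to zero as $|z'|\to\infty$, by stationary phase. By Wick's formula, that variance therefore tends to zero as $L\to\infty$. Hence
\[
\int\chi(x)\mathsf p(x/\eps)\,dx\to\int\chi\,\mathsf m\,dx\quad\text{in }L^1(\mathbb P).
\]
This is (ii) for $\phi_n$. For (iii), use the weights $\chi\Re\alpha_k$ and sum over $k$. By~\eqref{eq:wick}, the limit density is $\Re\E[N(x,\Psi_x^n)\overline{\Psi_x^n}]=|A_n|^2\Re\Sigma_c^n+\rho_n\Re\Sigma_d^n$.

The limiting moments of $\phi_n$ are bounded uniformly in $n$. By Theorem~\ref{thm:strong} and H\"older's inequality, replacing $\phi_n$ by $\psi_\eps$ changes each quantity in (i)--(iv), in the stated norm, by an amount whose upper limit as $\eps\to0$ is at most $C(e_n+e_n^2)^{1/(K+1)}$. The limits for $(A_n,u_n)$ converge to those for $(A,u)$, because $(A_n,u_n)\to(A,u)$ in $L^2$ with uniform bounds. Letting $n\to\infty$ and using~\eqref{eq:en} proves (i)--(iv).

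A solution of~\eqref{eq:sys} exists by Lemma~\ref{lem:exist}, and we have proved (i) and (ii) for every solution. Their left sides do not depend on the solution chosen. Statement (i) determines $A$, and then (ii) determines the Fourier transform of $u(x,v)\,dv$. Hence the solution is unique.
\end{proof}

\section{Reconstruction of absorption}\label{sec:inv}

We now describe what the theorem means for photoacoustic data. Let $\Omega$ be smooth, bounded and convex. Suppose that $\kappa(x,\cdot)=0$, $\alpha_0=a_\infty$ and $\alpha_k=0$ ($k\ge1$) for $x\notin\Omega$, and that the sources vanish for $x\in\Omega$.

\subsection{Incoherent illumination}

\begin{corollary}\label{cor:inc}
Let $F=0$. Then the limit intensity $u$ solves the boundary value problem~\eqref{eq:rte}, with
\[
\sigma_{a,k}=(k+1)!\,\Re\alpha_k,\qquad f_-(x,v)=\int_0^\infty e^{-a_\infty t}q(x-tv,v)\,dt .
\]
The data $H_\eps$ converge to $H=\Sigma_a(\aver u)\aver u$ in the sense of Theorem~\ref{thm:main}(iii).
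\end{corollary}
\begin{proof}
The first equation of~\eqref{eq:sys} gives $A=0$, and $\Sigma_d(x,0,\rho)=\sum(k+1)!\,\alpha_k\rho^k$ by~\eqref{eq:eff}. By convexity, the backward ray from a point of $\Gamma_-$ stays outside $\Omega$. Integrating the second equation along this ray gives $f_-$.
\end{proof}

The boundary data can be arbitrarily large, and they are bounded below if $q>0$ on a spherical shell around $\Omega$. The reconstruction results of~\cite[Section 3.2]{RZ25} thus apply, under their stated hypotheses, to the limit of the wave data. The coefficients they recover are $(k+1)!\Re\alpha_k$. Reading these as the material coefficients overestimates two-photon absorption by a factor of $2$ and three-photon absorption by a factor of $6$.

\subsection{Coherent illumination}

Specializing~\eqref{eq:eff} and Theorem~\ref{thm:main}(iii) to two-photon absorption gives the following.

\begin{corollary}
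Let $K=1$, with $\alpha_0$ and $\alpha_1$ real. Then
\begin{gather*}
\Sigma_c=\alpha_0+\alpha_1(I+2\rho),\qquad \Sigma_d=\alpha_0+2\alpha_1(I+\rho),\\
H=\alpha_0(I+\rho)+\alpha_1\bigl(2(I+\rho)^2-I^2\bigr).
\end{gather*}
\end{corollary}

Wherever $\alpha_1I>0$, the beam and the diffuse light are absorbed at different rates, while~\eqref{eq:rte} assigns one rate to all directions. The two-photon signal is $\alpha_1(I+\rho)^2$ times the factor $2-(I/(I+\rho))^2$. This factor is $1$ for an unscattered beam and $2$ for fully developed speckle. It depends on the local coherent fraction, so no rescaling of $\alpha_1$ that is independent of the illumination can account for it.

\section{Concluding remarks}

We have obtained the kinetic limit of the Helmholtz equation with multi-photon absorption for sources of any strength, together with the limit of the photoacoustic data. The result justifies the semilinear transport equation for incoherent light, corrects its coefficients, and identifies the system that replaces it for a laser beam.

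The proof uses a Gaussian medium and a positive background absorption, which may be arbitrarily small, and it gives no rate of convergence. It also needs the absorption to dominate the Kerr refraction. Without this, \eqref{eq:mono} fails and stationary speckle patterns may become unstable~\cite{GW}, and we do not know the limit. Finally, since multi-photon imaging is usually done with lasers, it would be useful to extend the inverse theory of~\cite{RZ25} to the system~\eqref{eq:sys}.

\end{document}
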